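\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Lie}{Lie}

\newcommand{\D}{\mathsf{D}_4}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Fb}{\overline{F}}
\newcommand{\gSL}{\mathbf{SL}}
\newcommand{\gGL}{\mathbf{GL}}
\newcommand{\gPGL}{\mathbf{PGL}}
\newcommand{\gSpin}{\mathbf{Spin}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\gmu}{\boldsymbol{\mu}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}

\title{Serre's Conjecture II for trialitarian groups with an element of order~$2$}
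\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20G15, 11E72, 12G10}
\keywords{Trialitarian group, Allen invariant, Serre's Conjecture II,
cohomological dimension, pencil of quadrics.}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected group of type $^3\D$ or $^6\D$ over a
perfect field $F$ of cohomological dimension at most~$2$. Serre's
Conjecture~II predicts that $H^1(F,G)=1$. This was known when the
Allen invariant of $G$ has index at most~$2$, which forces $G$ to be
isotropic. We prove it whenever $G(F)$ contains an element of
order~$2$, or equivalently whenever $G$ becomes quasi-split over an
extension of degree not divisible by~$8$. This class includes
anisotropic groups. The conjecture follows for all groups of type $\D$
if algebras of exponent~$2$ over finite extensions of $F$ have index
at most~$4$. For arbitrary $G$ we show that every torsor reduces to a
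maximal torus.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a simply connected group of type $\D$ over a field $F$,
with center $Z$. The Galois action on the Dynkin diagram defines a
cubic \'etale $F$-algebra $L$, and $G$ is called \emph{trialitarian}
if $L$ is a field. The three representations of dimension~$8$ give
rise to a central simple $L$-algebra $E$ of degree~$8$ and exponent at
most~$2$, the \emph{Allen invariant} of $G$. Its Brauer class encodes
the Tits class of $G$ in $H^2(F,Z)$. In view of the exact sequence
\begin{equation}
  \label{eq:seq}
  H^1(F,G)\longrightarrow H^1(F,G/Z)\longrightarrow H^2(F,Z),
\end{equation}
the groups with the same invariants $L$ and $E$ as $G$ are the twists
${}_\xi G$ with $\xi\in H^1(F,G)$. Knus and Tignol \cite{KT} study
the groups of type $^3\D$ with an outer automorphism of order~$3$. For
those groups $E$ is split, so that they can be handled by means of
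cyclic compositions. When $E$ is not split, much less is known about
$H^1(F,G)$. The basic open problem is Serre's Conjecture~II
\cite[III.3.1]{Serre}, according to which this set is trivial if $F$
is perfect of cohomological dimension at most~$2$.

The conjecture is stated for all semisimple simply connected groups.
It is a theorem of Merkurjev and Suslin for inner type $\mathsf{A}$
(see \cite{Suslin}), and of Bayer-Fluckiger and Parimala \cite{BP} for
the other classical types and for $\mathsf{G}_2$ and $\mathsf{F}_4$.
For trialitarian groups, Gille \cite{Gille:01} proved it when $E$ has
index at most~$2$; see also Chernousov \cite{Chernousov}. This
suffices over fields where index and exponent agree (see \cite{CGP}).
The groups covered by Gille's theorem turn out to be exactly the
isotropic ones, and to our knowledge the conjecture has not been
proved for any anisotropic trialitarian group. We refer to
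\cite{Gille:10} and \cite{Gille:19} for surveys.

We prove in Theorem~\ref{th:serre} that \emph{Conjecture~II holds for
every trialitarian group $G$ such that $G(F)$ contains an element of
order~$2$.} By Proposition~\ref{prop:equiv}, these are the groups that
become quasi-split over an extension of degree not divisible by~$8$.
Their Allen invariants may have index~$4$, and the groups are then
anisotropic (Example~\ref{ex:aniso}). We classify them in
Corollary~\ref{cor:class}. Corollary~\ref{cor:u} gives the conjecture
for all groups of type $\D$ over fields whose finite extensions carry
no algebra of exponent~$2$ and index greater than~$4$. We do not
obtain the whole conjecture in type $\D$; in particular, the case
where $E$ is a division algebra remains open. What we prove without
restriction on $G$ is that every class in $H^1(F,G)$ comes from a
maximal torus (Theorem~\ref{th:toral}).

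Our method is to join a given torsor to the trivial one by a family
over the projective line with at most four branch points, and then to
remove the branch points by a change of variable. Each of the two
steps amounts to finding a conic through two given points on an
intersection of two quadrics. Several ingredients have a history.
Intersecting a parabolic subgroup with its Galois conjugate goes back
to Harder \cite{Harder:66}. Torsors over the line were applied to
Conjecture~II by Gille \cite{Gille:01}. Conics on intersections of two
quadrics are a basic tool in \cite{CSS}, and
Proposition~\ref{prop:four} is an analogue, one cohomological degree
higher, of Mestre's work \cite{Mestre} on Brauer classes with four
poles.

The results on quadrics are in \S\ref{sec:pencils}. The family of
torsors is constructed in \S\ref{sec:torsors}, which is the core of
the paper, and the consequences for Conjecture~II are drawn in
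\S\ref{sec:groups}.

For unexplained terms we refer to \cite{BoI}. From now on $F$ is a
perfect field of cohomological dimension at most~$2$, with algebraic
closure $\Fb$, and trialitarian groups are simply connected. If $F$ is
finite or of characteristic~$2$, then every Allen invariant is split
and Gille's theorem applies. We therefore assume that $F$ is infinite
and of characteristic different from~$2$.

\section{Pencils of quadrics}
\label{sec:pencils}

Let $F'$ be a finite extension of $F$. The following facts will be
used without further reference. We have $I^3F'=0$, and by Merkurjev's
theorem the Clifford invariant $I^2F'\to\Br(F')$ is injective (see
\cite{EKM}). Hence every form in $I^2F'$ is isometric to all its
nonzero scalar multiples, and represents every element of
$F'^\times$. This applies to the norm form $n_D$ of a quaternion
$F'$-algebra $D$, so that $H^1\bigl(F',\gSL_1(D)\bigr)=1$. The
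transfer along $\Tr_{F'/F}$ maps $I^2F'$ to $I^2F$, and induces the
corestriction on Clifford invariants \cite{Arason}. Finally, a sum of
$m$ quaternion classes is the Clifford invariant of a form of
dimension $2m+2$ in $I^2F'$.

Let $M$ be an \'etale $F$-algebra of dimension $n\geq3$, let $W$ be a
free $M$-module of rank~$4$, and let $\varphi\colon W\to M$ be a
nondegenerate quadratic form with polar form $b$. For $c\in M$ we
write $\varphi_c$ for the quadratic form
$w\mapsto\Tr_{M/F}\bigl(c\varphi(w)\bigr)$ over $F$. Since
$M\otimes_F\Fb\cong\Fb^n$, a vector in $W\otimes_F\Fb$ has $n$
components. We call it \emph{unimodular} if none of them is zero.

\begin{lemma}
  \label{lem:conic}
  Let $\Lambda\subset M$ be an $F$-subspace of codimension~$2$, with
  orthogonal $\Lambda^\perp$ for the trace form. Let $w_0$,
  $w_1\in W$ be linearly independent over $M$, with $\varphi(w_0)$,
  $\varphi(w_1)\in\Lambda$. Assume that
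  \begin{enumerate}
  \item[(a)] $\varphi_d$ has rank at least~$12$ for every nonzero
    $d\in\Lambda^\perp$;
  \item[(b)] there exists $c\in\Lambda^\perp\cap M^\times$ such that
    $\Tr_{M/F}\bigl(c\,b(w_0,w_1)\bigr)=0$ and $\varphi_c$ has Witt
    index at least~$3$.
  \end{enumerate}
  Then there exist $w_2\in W$ and $\gamma\in F^\times$ such that the
  polynomial
  \[
  w(X,Y)=X^2w_0+XYw_2+\gamma Y^2w_1
  \]
  has the following properties: the coefficients of
  $\varphi\bigl(w(X,Y)\bigr)$ lie in $\Lambda$, and $w(x,y)$ is
  unimodular for every nonzero $(x,y)\in\Fb^2$.
\end{lemma}

\begin{proof}
  The coefficients of $\varphi\bigl(w(X,Y)\bigr)$ are
  \begin{equation}
    \label{eq:coeff}
    \varphi(w_0),\quad b(w_0,w_2),\quad
    \varphi(w_2)+\gamma b(w_0,w_1),\quad \gamma b(w_1,w_2),\quad
    \gamma^2\varphi(w_1).
  \end{equation}
  If $b(w_0,w_1)\in\Lambda$, we take $w_2=0$ and $\gamma=1$.
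  Otherwise, complete $c$ to a basis $c$, $c'$ of $\Lambda^\perp$. The
  plane $U=Fw_0+Fw_1$ is totally isotropic for $\varphi_c$ and
  hyperbolic for $\varphi_{c'}$. Let $N\supset U$ be the orthogonal of
  $U$ for the nondegenerate form $\varphi_c$. We have $N=U\oplus N_0$,
  where $N_0$ consists of the vectors orthogonal to $U$ for both
  forms. The restriction of $\varphi_c$ to $N_0\cong N/U$ is
  nondegenerate of dimension $4n-4$, and it is isotropic by~(b). The
  cone $C\subset N_0$ defined by $\varphi_c=0$ is therefore
  geometrically irreducible, it spans $N_0$, and its $F$-points are
  Zariski dense. We exhibit two nonempty open subsets of $C$.

  First, $\varphi_{c'}$ does not vanish identically on $C$. If it did,
  then $N_0$ would be totally isotropic for $\varphi_{c'-\lambda c}$,
  for some $\lambda\in F$. But $N_0$ has codimension~$4$ in $W$,
  whereas (a) shows that a totally isotropic subspace has codimension
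  at least~$6$.

  Next, $N$ generates $W$ as an $M$-module. Indeed, the
  $\varphi_c$-orthogonal of $MN$ is an $M$-submodule contained in $U$,
  and it is zero because $w_0$, $w_1$ are independent over $M$ and
  $M\neq F$. Hence, for each field factor $M_i$ of $M$, the vectors of
  $N_0$ whose image in $W\otimes_MM_i$ lies in $M_iw_0+M_iw_1$ form a
  proper subspace of $N_0$. The cone $C$ is not contained in the union
  of these subspaces.

  We may thus find $w_2\in C(F)$ such that $\varphi_{c'}(w_2)\neq0$
  and $w_0$, $w_1$, $w_2$ are independent over $M$. Let
  \[
  \gamma=-\varphi_{c'}(w_2)\cdot
  \Tr_{M/F}\bigl(c'b(w_0,w_1)\bigr)^{-1}\in F^\times.
  \]
  Each of the elements \eqref{eq:coeff} is then orthogonal to $c$ and
  $c'$, so it lies in $\Lambda$. Unimodularity follows from the
  independence of $w_0$, $w_1$, $w_2$.
\end{proof}

We write $F(p)$ for the residue field of a closed point $p$ of the
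projective line $\PP$ over $F$. The point $(x:y)$ has coordinate
$x/y$.

\begin{proposition}
  \label{prop:four}
  Let $\Delta$ be a set of closed points of
  $\PP\setminus\{0,\infty\}$ whose degrees add up to at most~$4$, and
  let $D_p$ be a quaternion $F(p)$-algebra for each $p\in\Delta$.
  There exists an $F$-morphism $f\colon\PP\to\PP$ with $f(0)=0$ and
  $f(\infty)=\infty$ such that $F(v)$ splits $D_{f(v)}$ for every
  $v\in f^{-1}(\Delta)$.
\end{proposition}

\begin{proof}
  After adding rational points with split algebras, we may assume that
  $M=\prod_{p\in\Delta}F(p)$ has dimension~$4$. Let $\tau\in M^\times$
  be the value of the coordinate function. Its components
  $\tau_1,\ldots,\tau_4\in\Fb$ are distinct. We apply
  Lemma~\ref{lem:conic} with
  \[
  W=D=\prod_{p\in\Delta}D_p,\qquad \varphi=\Nrd,\qquad
  \Lambda=F+F\tau,\qquad w_0=1.
  \]
  The components of $d\in\Lambda^\perp$ satisfy
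  $\sum d_i=\sum d_i\tau_i=0$. If $d\neq0$, at least three of them are
  nonzero, hence (a) holds.

  The equation $\Nrd(z)=\tau$ has a solution in $D$. It defines the
  Weil restriction of a smooth affine quadric, so its solutions are
  Zariski dense in this variety, on which the map $\Trd$ to the affine
  space of $M$ is dominant. We may therefore choose $w_1\in D$ with
  $\Nrd(w_1)=\tau$ such that $r=\Trd(w_1)=b(w_0,w_1)$ satisfies two
  open conditions: $r^2-4\tau$ is invertible, and any three of the
  four vectors $(1,\tau_i,r_i)\in\Fb^3$ are linearly independent. By
  the first condition, $w_0$ and $w_1$ are independent over $M$. By
  the second, a nonzero $c\in M$ orthogonal to $1$, $\tau$ and $r$ is
  invertible.

  The form $\varphi_c$ has dimension~$16$ and lies in $I^2F$. Its
  Clifford invariant is $\cores_{M/F}[D]$. By a theorem of Rosset and
  Tate \cite{RT}, the corestriction of a quaternion class from an
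  extension of degree $m$ is a sum of at most $m$ quaternion classes.
  Hence $\varphi_c$ is Witt equivalent to a form of dimension~$10$,
  and (b) holds.

  Let $w$ be the polynomial given by Lemma~\ref{lem:conic}, and write
  $\Nrd(w)=A+\tau B$, where $A$, $B\in F[X,Y]$ are quartic forms. The
  pair $(A,B)$ takes the value $(1,0)$ at $(1,0)$ and the value
  $(0,\gamma^2)$ at $(0,1)$. Thus $f=-A/B$ fixes $\infty$ and~$0$.
  Suppose $f(v)=p\in\Delta$, and let $(x,y)$ be coordinates of $v$ in
  $F(v)$. The induced map $M\to F(p)\to F(v)$ sends $\tau$ to the
  value of $f$ at $v$, so $A+\tau B$ vanishes at $(x,y)$. (If $B$
  vanishes there, then so does $A$, because $f(v)\neq\infty$.) The
  image of $w(x,y)$ in $D_p\otimes_{F(p)}F(v)$ thus has reduced norm
  zero. It is nonzero since $w(x,y)$ is unimodular, hence this algebra
  is split.
\end{proof}

\section{Root subgroups and families of torsors}
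\label{sec:torsors}

Let $G$ be a trialitarian group over $F$, with cubic field $L$ and
Allen invariant $E$. Let $\alpha_1,\ldots,\alpha_4$ be simple roots of
$G_{\Fb}$, with $\alpha_2$ the central vertex, and let $\alpha_0$ be
the highest root. The coroots satisfy
\begin{equation}
  \label{eq:coroots}
  \alpha_0^\vee-\alpha_1^\vee-\alpha_3^\vee-\alpha_4^\vee
  =2\alpha_2^\vee.
\end{equation}
By a \emph{root subgroup of type $\mathsf{A}_1$} we mean an
$F$-subgroup $S\subset G$ that is generated over $\Fb$ by two opposite
root groups. All such subgroups are conjugate under $G(\Fb)$.

The normalizer $H$ of $S$ is the centralizer of $-1\in S$. It is
connected because $G$ is simply connected, and up to conjugation its
roots are $\pm\alpha_0$, $\pm\alpha_1$, $\pm\alpha_3$, $\pm\alpha_4$.
The Galois group permutes the three simple factors other than $S$ in
the same way as the outer vertices of the Dynkin diagram. By
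\eqref{eq:coroots}, we thus have
\begin{equation}
  \label{eq:H}
  S=\gSL_1(Q_0),\qquad
  H=\bigl(\gSL_1(Q_0)\times R_{L/F}\gSL_1(Q)\bigr)/\gmu_2
\end{equation}
for quaternion algebras $Q_0$ over $F$ and $Q$ over $L$, with $\gmu_2$
embedded diagonally. The representation $\Lie(G)/\Lie(H)$ of $H$ is an
$F$-form of the tensor product of the four $2$-dimensional
representations. For $i=1$, $3$, $4$, the fundamental representation
attached to $\alpha_i$ contains the tensor product of the
$2$-dimensional representations of the factors $\alpha_0$ and
$\alpha_i$. Comparing Tits algebras (see \cite[\S27]{BoI}), we obtain
\begin{equation}
  \label{eq:tits}
  \cores_{L/F}[Q]=[Q_0]\qquad\text{and}\qquad [E]=[Q_0]_L+[Q].
\end{equation}

\begin{theorem}
  \label{th:main}
  Let $\xi\in H^1(F,G)$. If $G$ and ${}_\xi G$ are both isotropic over
  the same quadratic field extension of $F$, then $\xi=1$.
\end{theorem}

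We prepare the proof with three lemmas. For the rest of this section
we fix $\xi$ and an extension $K=F(\sqrt\delta)$ as in the theorem,
and we write $\iota$ for the nontrivial automorphism of $K/F$.

\begin{lemma}
  \label{lem:root}
  Every trialitarian $F$-group that is isotropic over $K$ has a root
  subgroup of type $\mathsf{A}_1$ that is split by $K$.
\end{lemma}

\begin{proof}
  The group is still trialitarian over $K$, so the central vertex is
  circled in its Tits index over $K$ \cite{Tits}. The variety $X$ of
  parabolic subgroups of the corresponding type thus has a $K$-point.
  It follows that $R_{K/F}(X_K)$ is rational, and its $F$-points are
  Zariski dense. As the type is self-opposite, there is $P\in X(K)$
  such that $P$ and $\iota(P)$ are opposite. The centers of their
  unipotent radicals are opposite root groups. They generate a
  $K$-subgroup isomorphic to $\gSL_2$, which is stable under $\iota$
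  and therefore descends to $F$.
\end{proof}

Fix such a subgroup $S$ of $G$, and let $H$, $Q_0$, $Q$ be as in
\eqref{eq:H}. We may also write $H=\widehat H/\Gm$, where
\[
\widehat H=\bigl\{(x_0,x)\in\gGL_1(Q_0)\times R_{L/F}\gGL_1(Q)\mid
\Nrd(x)=\Nrd(x_0)\bigr\}
\]
and $\Gm$ is embedded diagonally. We denote by $[x_0,x]$ the image of
$(x_0,x)$ in $H$, and by a bar the conjugation of quaternions. Since
$K$ splits $Q_0$, there is a pure quaternion $i\in Q_0$ with
$i^2=\delta$. The idempotent
$e=\frac12(1+i/\sqrt\delta)\in Q_0\otimes_FK$ satisfies
$\iota(e)=\bar e=1-e$. Let $Q^0$ be the space of pure quaternions in
$Q$, and let
\[
W=\{s\in Q\otimes_FK\mid\iota(s)=\bar s\}=L\oplus\sqrt\delta\,Q^0.
\]
The reduced norm restricts to a nondegenerate quadratic form
$\varphi\colon W\to L$ of dimension~$4$. In the Witt ring of $L$,
\begin{equation}
  \label{eq:phi}
  \varphi=\langle1,-\delta\rangle+\langle\delta\rangle n_Q.
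\end{equation}

Let $R$ be a commutative $F$-algebra, and let $s\in W\otimes_FR$ be
such that $a=\varphi(s)$ lies in $R^\times$. The element
\[
g(s)=[ae+\bar e,\ s]\in H(K\otimes_FR)
\]
satisfies $g(s)\,\iota\bigl(g(s)\bigr)=[a,a]=1$. It is thus a cocycle,
and it defines an $H$-torsor $\eta(s)$ over $R$. For $u\in R^\times$
we have
\begin{equation}
  \label{eq:scale}
  \eta(u^2s)\cong\eta(s),
\end{equation}
because $g(u^2s)=y\,g(s)\,\iota(y)^{-1}$ with
$y=[ue+u^{-1}\bar e,\,1]$.

\begin{lemma}
  \label{lem:present}
  There exists $s\in W$ with $\varphi(s)\in F^\times$ such that, for
  every $\gamma\in F^\times$, the image of $\eta(\gamma s)$ in
  $H^1(F,G)$ is $\xi$.
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:root}, the group ${}_\xi G$ has a root subgroup
  $\gSL_1(Q'_0)$ split by $K$. Since this subgroup is conjugate to $S$
  over $\Fb$, the class $\xi$ is the image of a class
  $\eta\in H^1(F,H)$ that twists $Q_0$ into $Q'_0$. Let $Q'$ be the
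  twist of $Q$ by $\eta$, and let $\partial\colon H^1(F,H)\to\Br(F)$
  be the connecting map given by \eqref{eq:H}. Then
  \[
  [Q'_0]=[Q_0]+\partial\eta\qquad\text{and}\qquad
  [Q']=[Q]+(\partial\eta)_L.
  \]
  The first equation shows that $K$ splits $\partial\eta$, so
  $\partial\eta=(\delta,a)_F$ for some $a\in F^\times$. By
  \eqref{eq:phi} and the second equation, the form
  $\varphi\perp\langle-a,a\delta\rangle$ lies in $I^2L$ and has
  Clifford invariant $[Q']$. It is therefore Witt equivalent to
  $n_{Q'}$, whence
  \[
  \varphi\perp\langle-a\rangle\cong
  n_{Q'}\perp\langle-a\delta\rangle.
  \]
  The right side is isotropic, since $n_{Q'}$ represents $a\delta$.
  Hence $\varphi(s)=a$ for some $s\in W$.

  The map $\partial$ is also the connecting map of
  $1\to\Gm\to\widehat H\to H\to1$. Lifting $g(\gamma s)$ to
  $\widehat H$, we get
  $\partial\eta(\gamma s)=(\delta,\gamma^2a)_F=\partial\eta$. The
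  fiber of $\partial$ through $\eta$ is a quotient of
  $H^1\bigl(F,\gSL_1(Q'_0)\bigr)\times H^1\bigl(L,\gSL_1(Q')\bigr)$,
  which is trivial. Therefore $\eta(\gamma s)=\eta$.
\end{proof}

The last lemma describes what happens where $\varphi(s)$ vanishes. It
is at this point that we use the embedding of $H$ in $G$.

\begin{lemma}
  \label{lem:local}
  Let $O=F'[[\pi]]$, where $F'/F$ is a finite extension. Let
  $s\in W\otimes_FO$ be unimodular modulo $\pi$, and suppose that
  $a=\varphi(s)$ is a nonzero element of $\pi O$. Let $\mathcal{P}$ be
  the $G$-torsor over $F'((\pi))$ induced by $\eta(s)$. There is a
  quaternion $F'$-algebra $D$ with the following property: if $O'$ is
  a complete discrete valuation ring dominating $O$ whose residue
  field splits $D$, then the pullback of $\mathcal{P}$ to the field of
  fractions of $O'$ extends to a $G$-torsor over $O'$.
\end{lemma}

\begin{proof}
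  The group $R_{K\otimes L/F}\gSL_1(Q\otimes_FK)$ acts on
  $(W,\varphi)$ by $s\mapsto xs\,\iota(x)^{-1}$, and this action
  changes $g(s)$ into a cohomologous cocycle. Over $\Fb$ it is the
  action of $\gSL_2\times\gSL_2$ by left and right multiplication on
  each of three copies of the $2\times2$ matrices. The trace does not
  vanish identically on the orbit of a nonzero matrix, and the
  $F'$-points of the group are Zariski dense. Since $s$ is unimodular
  modulo $\pi$, we may therefore assume that $\Trd(s)$ is a unit in
  $L\otimes_FO$.

  By Hensel's lemma, the polynomial $T^2-\Trd(s)T+a$ then has a root
  $u\in(L\otimes_FO)^\times$. The other root is $au^{-1}$, and
  $au^{-1}-u$ is a unit. The element
  \[
  e'=(s-u)(au^{-1}-u)^{-1}\in W\otimes_FO
  \]
  has reduced trace~$1$ and reduced norm~$0$. Thus $e'$ is an
  idempotent with $\iota(e')=\bar e'=1-e'$, and
  $s=au^{-1}e'+u\bar e'$. Define a cocharacter $\chi$ of $H$ over
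  $K\otimes_FO$ and a cocycle $g_0\in H(K\otimes_FO)$ by
  \[
  \chi(z)=[ze+\bar e,\ ze'+\bar e'],\qquad
  g_0=[1,\ u^{-1}e'+u\bar e'].
  \]
  Then $g_0$ commutes with $\chi$, and
  \[
  g(s)=\chi(a)\,g_0,\qquad \iota(\chi)=\chi^{-1}.
  \]
  Let $\mathcal{G}$ be the twist of $G_O$ by $g_0$. It is a semisimple
  group scheme over $O$, on which the Galois action is
  $\iota_0=\Int(g_0)\circ\iota$. We still have
  $\iota_0(\chi)=\chi^{-1}$. Under twisting by $g_0$, the cocycle
  $g(s)$ of $G$ corresponds to the cocycle $\chi(a)$ of $\mathcal{G}$.

  The image of $z^2$ under $\chi$ is
  $[ze+z^{-1}\bar e,\,ze'+z^{-1}\bar e']$. So, locally for the \'etale
  topology, $2\chi$ is a sum of four coroots, one from each simple
  factor of $H$. The Weyl group of $H$ changes their signs
  independently, hence \eqref{eq:coroots} shows that \emph{$\chi$ is a
  coroot of $G$}. Consider the subgroup $\gSL_2$ generated by the two
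  corresponding root groups, which are the only root groups of weight
  $\pm2$ for $\chi$. It is normalized by the centralizer of $\chi$, so
  it does not depend on the choice of a maximal torus containing the
  image of $\chi$. It is also unchanged if $\chi$ is replaced by
  $\chi^{-1}$. Therefore it descends to a subgroup scheme
  $\gSL_1(\mathcal{D})$ of $\mathcal{G}$, where $\mathcal{D}$ is an
  Azumaya $O$-algebra of degree~$2$. The cocycle $\chi(a)$ takes its
  values in this subgroup.

  Let $D=\mathcal{D}/\pi\mathcal{D}$. If $O'$ is as in the statement,
  then $\mathcal{D}\otimes_OO'$ is split because $O'$ is complete.
  Hence $\chi(a)$ is a trivial cocycle over the field of fractions of
  $O'$. Over this field $g(s)$ is therefore cohomologous in $G$ to
  $g_0$, which defines a torsor over $O'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
  Let $s\in W$ be as in Lemma~\ref{lem:present}. If $s\in L$, then
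  $s^2\in F^\times$, hence $s\in F^\times$ because $[L:F]=3$. In this
  case $\xi$ is the image of the trivial torsor $\eta(1)$. We may thus
  assume that $1$ and $s$ are linearly independent over $L$.

  We apply Lemma~\ref{lem:conic} to $(W,\varphi)$, with $M=L$,
  $\Lambda=F$, $w_0=1$ and $w_1=s$. Condition~(a) holds because $L$ is
  a field. Choose a nonzero $c\in L$ such that
  $\Tr_{L/F}(c)=\Tr_{L/F}\bigl(c\,b(1,s)\bigr)=0$. The transfer of
  $\langle c\rangle$ is an isotropic form of dimension~$3$, so it is
  Witt equivalent to a form of dimension~$1$. By \eqref{eq:tits}, the
  transfer of $\langle c\rangle n_Q$ is Witt equivalent to $n_{Q_0}$.
  It follows from \eqref{eq:phi} that the $12$-dimensional form
  $\varphi_c$ is Witt equivalent to a form of dimension $2+4=6$. Hence
  (b) holds.

  Let $w(X,Y)$ be the resulting polynomial. Then
  $\varphi\bigl(w(X,Y)\bigr)$ is a quartic form with coefficients in
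  $F$, which does not vanish at $0$ or $\infty$. Let
  $\Delta\subset\PP$ be the set of its zeros. By \eqref{eq:scale}, the
  torsors $\eta\bigl(w(t,1)\bigr)$ and $\eta\bigl(w(1,t^{-1})\bigr)$
  on the two standard charts glue to an $H$-torsor over
  $\PP\setminus\Delta$. Let $\mathcal{P}$ be the induced $G$-torsor.
  Since $w(1,0)=1$ and $w(0,1)=\gamma s$, the fiber of $\mathcal{P}$
  at $\infty$ is trivial, and its fiber at $0$ has class $\xi$.

  The values of $w$ are unimodular, so Lemma~\ref{lem:local} applies
  to the completed local ring at each $p\in\Delta$. It yields a
  quaternion algebra $D_p$ over $F(p)$. Choose $f\colon\PP\to\PP$ for
  these algebras as in Proposition~\ref{prop:four}. At every point of
  $f^{-1}(\Delta)$, the torsor $f^*\mathcal{P}$ extends over the
  completed local ring. By patching (see \cite[\S4.1]{Harder:67}), it
  extends to a $G$-torsor over $\PP$. As $F$ is perfect, the theorem
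  of Raghunathan and Ramanathan \cite{RR} shows that every $G$-torsor
  over the affine line $\PP\setminus\{1\}$ is the pullback of a torsor
  over $F$. The fibers of $f^*\mathcal{P}$ at $0$ and $\infty$ are
  therefore isomorphic. These are the fibers of $\mathcal{P}$ at $0$
  and $\infty$, hence $\xi=1$.
\end{proof}

\section{Galois cohomology of trialitarian groups}
\label{sec:groups}

Let $G$ be a trialitarian group over $F$, with cubic field $L$ and
Allen invariant $E$. Recall that $\cores_{L/F}[E]=0$
\cite[\S43]{BoI}. We use Gille's theorem in the following form (see
\cite{Gille:01} or \cite{Gille:10}): \emph{if $E$ has index at
most~$2$, then $H^1(F,G)=1$ and $G$ is isotropic; if $E$ is split,
then $G$ is quasi-split.} It also applies over finite extensions of
$F$.

\begin{proposition}
  \label{prop:equiv}
  The following conditions are equivalent:
  \begin{enumerate}
  \item[(i)] $G$ is quasi-split over a finite extension of $F$ of
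    degree not divisible by~$8$;
  \item[(ii)] $E\otimes_FK$ has index at most~$2$ for some extension
    $K/F$ of degree at most~$2$;
  \item[(iii)] $G$ is isotropic over an extension of $F$ of degree at
    most~$2$;
  \item[(iv)] $G(F)$ contains an element of order~$2$;
  \item[(v)] $[E]=[Q_0]_L+[Q]$ for some quaternion algebras $Q_0$ over
    $F$ and $Q$ over $L$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  (i)$\Rightarrow$(ii). Let $F'/F$ be an extension as in (i). Then
  $E\otimes_FF'$ is split, so $E$ has index at most~$4$. By Albert's
  theorems (see \cite[\S16]{BoI}), $[E]$ is the Clifford invariant of
  a $6$-dimensional form in $I^2L$, which is isotropic over an
  extension of $L$ exactly when $E$ has index at most~$2$ over that
  extension. After scaling, we write this form as
  $\langle-1\rangle\perp\psi$. Let $c$, $c'$ be a basis of the
  elements of trace zero in $L$, and let $\psi_c$, $\psi_{c'}$ be the
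  transfers of $\langle c\rangle\psi$ and $\langle c'\rangle\psi$. If
  $v\neq0$ is a common zero of $\psi_c$ and $\psi_{c'}$, then
  $\psi(v)\in F$, and (ii) holds with $K=F\bigl(\sqrt{\psi(v)}\bigr)$.
  By the theorems of Amer--Brumer and Springer (see
  \cite[\S\S17--18]{EKM}), two quadratic forms have a nontrivial
  common zero over $F$ as soon as they have one over an extension of
  odd degree.

  Let $F_2$ be the fixed field of a Sylow $2$-subgroup in the Galois
  closure of $F'/F$. The degrees over $F_2$ of the field factors of
  $F'\otimes_FF_2$ are powers of~$2$ and add up to $[F':F]$, so one of
  them is at most~$4$. This factor has degree at most~$2$ over a
  subfield $F_2(\sqrt\delta)$ with $\delta\in F_2^\times$. For each
  field factor $L_i$ of $L\otimes_FF_2$, the form
  $\langle-1\rangle\perp\psi$ is then isotropic over
  $L_i(\sqrt\delta)$. If it is anisotropic over $L_i$, it contains a
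  scalar multiple of $\langle-1,\delta\rangle$, hence it contains
  $\langle-1,\delta\rangle$ because it lies in $I^2L_i$. If it is
  isotropic over $L_i$, then $\psi_{L_i}$ contains a $4$-dimensional
  form in $I^2L_i$. In both cases $\psi$ represents $\delta$ over
  $L_i$. Thus $\psi$ represents $\delta$ over $L\otimes_FF_2$, which
  gives the required common zero over $F_2$.

  (ii)$\Rightarrow$(i). A quaternion algebra with trivial
  corestriction over a cubic extension of $K$ is split by an extension
  of $K$ of degree at most~$2$ \cite[(43.9)]{BoI}. Hence $E$ is split
  by an extension of $F$ of degree dividing~$4$, over which $G$ is
  quasi-split by Gille's theorem.

  (ii)$\Rightarrow$(iii) also follows from Gille's theorem.

  (iii)$\Rightarrow$(iv). The group $G$ has a root subgroup of type
  $\mathsf{A}_1$. This is Lemma~\ref{lem:root}, unless $G$ is
  isotropic over $F$, in which case we use two opposite parabolic
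  $F$-subgroups in the same way. The element $-1$ of this subgroup has
  order~$2$.

  (iv)$\Rightarrow$(v). Since $L$ is a field, the center of $G$ has no
  nontrivial $F$-point. In a maximal torus of $G_{\Fb}$, the $12$
  noncentral elements of order~$2$ are the elements
  $\alpha^\vee(-1)$, one for each pair of roots $\pm\alpha$. Hence an
  element of order~$2$ of $G(F)$ lies in exactly one of the four
  simple factors of its centralizer. This factor is defined over $F$,
  and \eqref{eq:tits} applies.

  (v)$\Rightarrow$(ii). Take for $K$ a splitting field of $Q_0$.
\end{proof}

\begin{theorem}
  \label{th:serre}
  Let $G$ be a simply connected group of type $^3\D$ or $^6\D$ over a
  perfect field $F$ of cohomological dimension at most~$2$. If $G(F)$
  contains an element of order~$2$, or if $G$ satisfies any other of
  the conditions in Proposition~\ref{prop:equiv}, then $H^1(F,G)=1$.
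\end{theorem}

\begin{proof}
  Let $K$ be as in condition~(ii). If $K=F$, this is Gille's theorem.
  Otherwise, let $\xi\in H^1(F,G)$. The groups $G$ and ${}_\xi G$ have
  the same Allen invariant, so Gille's theorem shows that both are
  isotropic over $K$. By Theorem~\ref{th:main}, $\xi=1$.
\end{proof}

\begin{corollary}
  \label{cor:class}
  Trialitarian groups over $F$ with a rational element of order~$2$
  are classified up to isomorphism by the pair $(L,[E])$. For a given
  cubic field $L$, the classes that occur are those of the form
  $[Q]+(\cores_{L/F}[Q])_L$, where $Q$ is a quaternion $L$-algebra
  whose corestriction has index at most~$2$.
\end{corollary}

\begin{proof}
  The first assertion follows from Theorem~\ref{th:serre} and
  \eqref{eq:seq}, and \eqref{eq:tits} shows that $[E]$ has the stated
  form. Conversely, let $Q$ be given, with $\cores_{L/F}[Q]=[Q_0]$ for
  a quaternion $F$-algebra $Q_0$. Let $G_0$ be the quasi-split group
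  with cubic field $L$, let $Z$ be its center, and let $H_0$ be its
  subgroup \eqref{eq:H} with split quaternion algebras. The map
  $H_0/Z\to\gPGL_2\times R_{L/F}\gPGL_2$ has kernel $\gmu_2$, and the
  obstruction to lifting the class of $(Q_0,Q)$ is
  $[Q_0]+\cores_{L/F}[Q]=0$. Twisting $G_0$ by a lift yields the
  required group.
\end{proof}

\begin{corollary}
  \label{cor:u}
  Assume that every central simple $F$-algebra of exponent~$2$ has
  index at most~$4$. Then $H^1(F,G)=1$ for every trialitarian group
  $G$ whose Allen invariant is not a division algebra. If the same
  bound on the index holds over the cubic extensions of $F$, then
  Conjecture~II holds for all simply connected $F$-groups of
  type~$\D$.
\end{corollary}

\begin{proof}
  Every class in $I^2F$ is represented by a form of dimension~$6$.
  Hence every nondegenerate form of dimension~$7$ over $F$ has a
  $6$-dimensional subform in $I^2F$, and is therefore isotropic.

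  If $E$ has index at most~$4$, define $\psi$, $c$, $c'$ as in the
  proof of Proposition~\ref{prop:equiv}. The transfer of
  $\langle c\rangle(\langle-1\rangle\perp\psi)$ is hyperbolic because
  $\cores_{L/F}[E]=0$, and the transfer of $\langle c\rangle$ is
  isotropic. So the $15$-dimensional form $\psi_c$ has a totally
  isotropic subspace of dimension~$7$. On this subspace $\psi_{c'}$
  has a nontrivial zero. As before, condition~(ii) follows, and
  Theorem~\ref{th:serre} applies. The groups of type $^1\D$ and $^2\D$
  are covered by \cite{BP}.
\end{proof}

\begin{example}
  \label{ex:aniso}
  Let $L_0$ be a cubic number field, and define $G_0$, $H_0$, $Z$ over
  $\mathbb{Q}$ as in the proof of Corollary~\ref{cor:class}. Let $G$
  be the twist of $G_0$ by a versal $H_0/Z$-torsor, over a regular
  extension $F_1$ of $\mathbb{Q}$. Then $G$ has a rational element of
  order~$2$. Over a field that splits $L_0$, the torsor specializes to
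  one with quaternion algebras $(D_1,D_2,D_1,D_2)$, where
  $D_1\otimes D_2$ is a division algebra. By \eqref{eq:tits}, the
  Allen invariant of $G$ has index~$4$.

  Now, in the manner of Merkurjev \cite{Merkurjev}, repeatedly adjoin
  the function fields of all torsors under Weil restrictions of groups
  $\gSL_1(A)$, with $A$ central simple over a finite extension. The
  union $F$ has cohomological dimension at most~$2$ by Suslin's
  criterion \cite{Suslin}. These extensions are regular, and the
  function field of a torsor under a simply connected group does not
  lower the index of any central simple algebra (see \cite{MPW}). So
  $G_F$ is trialitarian with Allen invariant of index~$4$. It is
  anisotropic, since an isotropic group has a split root subgroup, in
  which case \eqref{eq:tits} gives index at most~$2$.
  Theorem~\ref{th:serre} applies to $G_F$.
\end{example}

Theorem~\ref{th:serre} leaves open the groups whose Allen invariant
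has index~$8$. It also leaves open those of index~$4$ that fail the
conditions of Proposition~\ref{prop:equiv}; we do not know whether
such groups exist over fields of cohomological dimension~$2$. Our last
result holds for all trialitarian groups. Its proof was suggested by
the correspondence of representations for the dual pair
$\D\times\D$ in $\mathsf{E}_8$ found by Loke \cite{Loke}.

\begin{theorem}
  \label{th:toral}
  Let $G$ be any trialitarian group over $F$. Every $\xi\in H^1(F,G)$
  lies in the image of $H^1(F,T)$ for some maximal $F$-torus $T$ of
  $G$.
\end{theorem}

\begin{proof}
  Let $V_1$, $V_2$, $V_3$ be the $8$-dimensional representations of
  $\gSpin_8$. The split group of type $\mathsf{E}_8$ contains the
  quotient of $\gSpin_8\times\gSpin_8$ by the diagonal copy of the
  center. Its Lie algebra decomposes as
  \[
  (\mathfrak{so}_8\oplus\mathfrak{so}_8)\oplus(V_1\otimes V_1)\oplus
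  (V_2\otimes V_2)\oplus(V_3\otimes V_3),
  \]
  and the diagonal action of $\Sym_3$ on the two factors extends to
  the whole group (see \cite{Elduque} for this model). The
  automorphism group of $\gSpin_8$ thus acts diagonally. We twist by a
  cocycle defining $G$, and then by $(1,\xi)$. The result is an
  $F$-group $\mathbf{E}$ of type $\mathsf{E}_8$ containing
  $(G\times{}_\xi G)/Z$, with an equivariant projection
  \[
  \mu\colon\Lie(\mathbf{E})\to\Lie(G)\oplus\Lie({}_\xi G).
  \]
  A maximal torus of $G\times{}_\xi G$ is split by a Galois extension
  with solvable group of order $2^a3^b$. Over a perfect field of
  cohomological dimension at most~$2$, a group of type $\mathsf{E}_8$
  that is split by a cyclic extension of degree~$2$ or~$3$ is split
  (see \cite{Gille:01} or \cite{Gille:10}). By induction $\mathbf{E}$
  is split. The $F$-points are therefore dense in the orbit
  $\mathcal{O}\subset\Lie(\mathbf{E})$ of root vectors, which has
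  dimension~$58$.

  Over $\Fb$, identify ${}_\xi G$ with $G$, and embed a maximal torus
  $T_0$ of $G$ diagonally in $G\times G$. The roots of $\mathbf{E}$
  that are trivial on $T_0$ are the $24$ roots
  $(\varepsilon,-\varepsilon)$, where $\varepsilon$ is a weight of
  some $V_i$. They form a system of type $\D$. Let
  $\mathcal{O}_0\subset\mathcal{O}$ be the orbit of root vectors of
  the corresponding subgroup. It is irreducible of dimension~$10$, and
  it spans the Lie algebra of that subgroup. Hence
  $\mu(\mathcal{O}_0)$ spans $\{(x,-x)\mid x\in\Lie(T_0)\}$, and for
  $y$ in a dense open subset $\mathcal{O}_0'$ of $\mathcal{O}_0$ we
  have $\mu(y)=(x,-x)$ with $x$ regular.

  Let $\mathfrak{n}$ be the sum of the $48$ root spaces of
  $G\times G$. For $y\in\mathcal{O}'_0$, the map $n\mapsto[n,y]$ is
  injective on $\mathfrak{n}$, because
  $\mu([n,y])=[n,(x,-x)]$. Its image lies in the sum of the nonzero
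  weight spaces of $T_0$, whereas $T_0$ fixes $\mathcal{O}_0$
  pointwise. The differential of the action map
  $(G\times G)\times\mathcal{O}'_0\to\mathcal{O}$ at $(1,y)$ thus has
  rank $48+10=58$, and this map is dominant.

  Choose an $F$-point of $\mathcal{O}$ in its image, and let $(x,x')$
  be its projection under $\mu$. Then $x\in\Lie(G)$ is regular
  semisimple, so its centralizer $T$ is a maximal $F$-torus; it is
  connected because $\operatorname{char}F\neq2$ \cite{Steinberg}.
  Moreover, $-x'\in\Lie({}_\xi G)$ is conjugate to $x$ over $\Fb$. The
  twist of $G/T$ by $\xi$ therefore has an $F$-point, which means that
  $\xi$ comes from $H^1(F,T)$.
\end{proof}

\end{document}
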